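\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\JS}{\mathcal Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\stp}[1]{\par\smallskip{\it Step #1.}\ }
\newcommand{\pf}{\par\smallskip{\it Proof.}\ }
\newcommand{\epf}{\hfill$\Box$\par\medskip}

\title{Characters and primitive quotients of countable nilpotent groups, linear and spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}\small
\noindent{\bf Abstract.} We prove that every primitive quotient of the C*-algebra of a countable virtually nilpotent group has exactly one tracial state. Hence the characters of such a group correspond bijectively to its primitive ideals. This settles the general case of a problem studied by Carey and Moran in 1984. We prove further that the C*-algebra generated by an infinite-dimensional irreducible representation, linear or projective, of a countable nilpotent group has a Cartan subalgebra, satisfies the UCT and absorbs the Jiang--Su algebra. It is therefore classified by its K-theory and its trace. No finite generation is assumed.
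\end{quotation}

\begin{quotation}\small
\noindent{\bf Table of Contents}

\noindent Part I\; Characters and primitive ideals

1\; Preliminaries to Part I

2\; Limits of polynomial averages

3\; Characters of virtually nilpotent groups

\noindent Part II\; Structure of the primitive quotients

4\; Preliminaries to Part II

5\; Construction of a Cartan subalgebra

6\; Comparison on the spectrum

7\; $\JS$-stability in the nilpotent case

8\; Heredity from a subgroup of finite index, and the spin case

9\; Summary and preceding works
\end{quotation}

\hd{Introduction.}
For a countable group $G$, two substitutes for the unitary dual are in common use: the set $E(G)$ of characters, and the space $\Prim(G)$ of primitive ideals of $C^*(G)$. Taking kernels gives a map $k:E(G)\to\Prim(G)$. For finitely generated nilpotent groups $k$ is bijective \cite{Ho,Ka}. Carey and Moran \cite{CM} proved the same for a large class of nilpotent groups. To our knowledge the general nilpotent case has remained open.

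A second problem concerns the algebra generated by an irreducible representation. For finitely generated nilpotent groups it is classifiable \cite{EM,EG}. Beyond finite generation, absorption of the Jiang--Su algebra $\JS$ was unknown even for simple twisted group algebras; see Omland \cite{Om}. The algebra is then an inductive limit of pieces of unbounded dimension, and such limits can fail to absorb $\JS$.

We solve both problems for all countable nilpotent groups. Some of our steps resemble the work of Hirai and Hora \cite{HH} on spin characters of $G(m,1,\infty)$. They obtain characters as limits along finite subgroups. They restrict the support of a spin character by looking at elements conjugate to a central multiple of themselves. They construct representations over a normal subgroup from intertwining operators. Here F\o lner sets take the place of finite subgroups, and each term of a central series takes the place of the central subgroup.

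The paper has two Parts. The main points of Part I are these.

(1) Averages of a polynomial map into a unitary group converge strongly (Theorem 2.1). So each matrix element of an irreducible representation has a limit under averaging by conjugation.

(2) By Baire's theorem the limit depends only on the kernel. This gives uniqueness of the trace and bijectivity of $k$ for virtually nilpotent groups (Theorems 3.1, 3.2). Both fail for hypercentral groups (Example 3.3).

The main points of Part II are these.

(3) If $x$ is central modulo a normal subgroup $N$, then either the character vanishes on $xN$, or $x$ lies in the algebra generated by $N$ (Lemma 5.1).

(4) Adjoining intertwining operators along a central series gives a Cartan subalgebra, hence the UCT (Theorem 5.3). Its spectrum is a tower of extensions by closed subgroups of the circle, and has dynamical comparison (Theorem 6.3).

(5) Every infinite-dimensional primitive quotient is $\JS$-stable (Theorem 7.4), hence classifiable. $\JS$-stability extends to virtually nilpotent groups and to projective representations (\S 8).

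Section 9 collects the results and compares them with earlier work.

\part{\Large Characters and primitive ideals}

\section{\large Preliminaries to Part I}

\hd{1.1. Characters.}
All groups are countable and discrete. The normalized positive-definite central functions on $G$ are identified with the tracial states of $C^*(G)$, and $E(G)$ is the set of extremal ones. For $f\in E(G)$ the associated representation $\pi_f$ is factorial. Its kernel $k(f)$ is a prime ideal of the separable algebra $C^*(G)$, hence primitive.

We say that a unital C*-algebra $A$ is {\it generated by} $G$ if $G$ is a countable subgroup of $U(A)$ with dense linear span. Then $G$ acts on $A$ by conjugation, and the invariant states are exactly the tracial states. If $G$ is amenable, such a state exists and $A$ is nuclear.

\hd{Theorem 1.1.} (\cite{MR,Po} for nilpotent groups, \cite{Ec} in general)
{\it If $G$ is virtually nilpotent, every primitive quotient of $C^*(G)$ is simple.}

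\hd{1.2. Projective representations.}
Let $\pi$ be a projective (= spin) unitary representation of $G$. The group generated by $\pi(G)$ is countable, and modulo scalars it is a quotient of $G$. So it is nilpotent, or virtually nilpotent, whenever $G$ is. Our results on algebras generated by such groups therefore cover linear and spin representations together.

\hd{1.3. Polynomial maps.}
For a map $R$ from a group $\Gamma$ to a group, and $m\in\Gamma$, put
$$(\partial_mR)(h):=R(h)R(hm)^{-1}.$$
Following \cite{Le}, we call $R$ {\it polynomial of degree} $<d$ if $\partial_{m_1}\cdots\partial_{m_d}R\equiv1$ for all $m_1,\dots,m_d\in\Gamma$. Degree $<0$ means $R\equiv 1$.

\hd{Lemma 1.2.}
{\it Let $N$ be a nilpotent group.

{\rm(i)} A map $N\to N$ given by a word in the variable and in constants from $N$ is polynomial.

{\rm(ii)} If $N$ is normal in $G$ and $g\in G$, then $N\ni h\mapsto hgh^{-1}$ is polynomial.}

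\pf (i) Let $c$ be the class of $N$. The derivative $\partial_{m_1}\cdots\partial_{m_{c+1}}R(h)$ is a word in $h$, the constants and the $m_i$. As an element of the free group on these letters, it becomes trivial when any one $m_i$ is set equal to $1$. So every nonconstant monomial in its Magnus expansion involves all of the $m_i$. The word therefore lies in the $(c+1)$-st term of the lower central series, and is trivial in $N$.

(ii) The derivative is $h\mapsto h(gmg^{-1}m^{-1})h^{-1}$, to which (i) applies.\epf

\section{\large Limits of polynomial averages}

\hd{2.1. A mean ergodic theorem.}
A sequence of finite sets $\Phi_n\subset\Gamma$ is {\it left F\o lner} if $|h\Phi_n\triangle\Phi_n|/|\Phi_n|\to0$ for all $h\in\Gamma$. For nilpotent targets the next theorem follows from the work of Walsh \cite{Wa} and Zorin-Kranich \cite{ZK}. We include a short proof, which is Walsh's argument for a single term.

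\hd{Theorem 2.1.}
{\it Let $R:\Gamma\to U(H)$ be polynomial, where $H$ is any Hilbert space, and let $(\Phi_n)$ be left F\o lner. Then $R_n:=|\Phi_n|^{-1}\sum_{h\in\Phi_n}R(h)$ converges strongly. The limit does not depend on $(\Phi_n)$.}

\pf We use induction on the degree, the case $R\equiv1$ being trivial. Let $H_0$ be the closed subspace of vectors $\xi$ for which $R_n\xi$ converges. It suffices to show that $R_n\xi\to0$ for $\xi\perp H_0$, since this forces $H_0=H$.

Suppose not. Put $\eta_n=R_n\xi$, and take a free ultrafilter $\omega$ with $\lim_\omega\|\eta_n\|>0$. Let $\xi'$ be the weak limit of $R_n^*\eta_n$ along $\omega$. Then $\langle\xi,\xi'\rangle=\lim_\omega\|\eta_n\|^2>0$. For fixed $h$, the F\o lner property gives
\begin{equation}\label{shift}
R(h)\xi'=\text{w-}\lim_\omega\frac1{|\Phi_n|}\sum_{m\in\Phi_n}R(h)R(hm)^{-1}\eta_n .
\end{equation}

Let $\widetilde H$ be the ultraproduct of the spaces $\ell^2(\Phi_n;H)$, formed with normalized counting measures. Let $\widetilde R(h)\in U(\widetilde H)$ act at the point $m\in\Phi_n$ by $(\partial_mR)(h)$. Then $\widetilde R$ is polynomial of smaller degree than $R$. Let $\widetilde\eta\in\widetilde H$ be given by the constant functions $\eta_n$, and define a contraction $T:\widetilde H\to H$ by
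$$T(f_n)_n=\text{w-}\lim_\omega|\Phi_n|^{-1}\sum_{m\in\Phi_n}f_n(m).$$
By (\ref{shift}), $R(h)\xi'=T\widetilde R(h)\widetilde\eta$. Hence $R_n\xi'=T\widetilde R_n\widetilde\eta$, which converges by the induction hypothesis. So $\xi'\in H_0$, contradicting $\langle\xi,\xi'\rangle>0$.

Two left F\o lner sequences can be interleaved to form a third, so they give the same limit.\epf

\hd{2.2. Fixed point sets.}
The following consequence will be needed in \S 7.

\hd{Proposition 2.2.}
{\it Let a nilpotent group $G$ act minimally on a compact metrizable space $Y$, with an invariant probability measure $\nu$. For $g\in G$, the set $K=\Fix(g)$ and its interior $O$ satisfy $\nu(K)=\nu(O)$.}

\pf Fix a left F\o lner sequence. For $S=K,O$ put
$$m_n^S(y)=|\Phi_n|^{-1}\sum_{h\in\Phi_n}1_S(hy).$$
Let $G_y$ be the stabilizer of $y$, and $G_y^0$ the subgroup of elements fixing a neighbourhood of $y$. Then $1_S(hy)$ is a diagonal matrix element of $h^{-1}gh$, in $\ell^2(G/G_y)$ if $S=K$ and in $\ell^2(G/G_y^0)$ if $S=O$. For any $g_n\in G$ the sequence $(\Phi_ng_n)$ is left F\o lner. By Lemma 1.2\,(i) and Theorem 2.1, $m_n^S(g_ny)$ therefore tends to a limit $t^S(y)$ which does not depend on $(g_n)$.

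The closed set $K\setminus O$ is nowhere dense, so some point $y_0$ has an orbit missing it. For each $n$ we have $m_n^K=m_n^O$ on a neighbourhood of $y_0$. Given $y$, minimality lets us choose $g_n$ with $g_ny$ in that neighbourhood. Hence $t^K=t^O$ everywhere. By dominated convergence, $\nu(K)=\int t^K d\nu=\int t^O d\nu=\nu(O)$.\epf

\section{\large Characters of virtually nilpotent groups}

\hd{3.1. Uniqueness of the trace.}
Step 2 below is modelled on a classical fact: a minimal homeomorphism for which all ergodic averages converge is uniquely ergodic \cite{Ox}.

\hd{Theorem 3.1.}
{\it Let $A$ be a simple C*-algebra generated by a virtually nilpotent group $G$. Then $A$ has exactly one tracial state $\tau$. For every $a\in A$, the element $\tau(a)1$ lies in the norm-closed convex hull of $\{gag^{-1}\,;\,g\in G\}$.}

\pf Take a nilpotent normal subgroup $N$ of finite index, representatives $t_1,\dots,t_r$ of $G/N$, and a left F\o lner sequence $(\Phi_n)$ in $N$. Put
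\begin{equation}\label{av}
\Av_n(a):=\frac1{r|\Phi_n|}\sum_{j=1}^r\sum_{h\in\Phi_n}(t_jh)\,a\,(t_jh)^{-1}.
\end{equation}

\stp1 Let $\pi$ be an irreducible representation of $A$. By Lemma 1.2\,(ii) and Theorem 2.1, the averages of $\pi(hah^{-1})$ over $h\in\Phi_n$ converge strongly for $a\in G$. By linearity and density they converge for all $a\in A$. The limit commutes with $\pi(N)$ by the F\o lner property. Hence $\pi(\Av_n(a))$ converges strongly to an operator commuting with $\pi(G)$, that is, to a scalar $t_\pi(a)$.

\stp2 Fix $a$. On the Polish space of pure states of $A$, the continuous functions $\varphi\mapsto\varphi(\Av_n(a))$ converge pointwise to $\varphi\mapsto t_{\pi_\varphi}(a)$. By Baire's theorem this limit has a point of continuity $\varphi_0$. Every irreducible $\pi$ is faithful, so its vector states are dense in the space of pure states \cite[3.4.1]{Di}. The limit function equals $t_\pi(a)$ on this dense set, and so $t_\pi(a)=t_{\pi_{\varphi_0}}(a)$. Thus $t(a):=t_\pi(a)$ does not depend on $\pi$.

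\stp3 Every state $\psi$ is the barycentre of a probability measure on the pure states. By dominated convergence, $\psi(\Av_n(a))\to t(a)$. If $\psi$ is tracial, this says $\psi=t$. A tracial state exists, so $\tau:=t$ is the only one. Moreover $\Av_n(a)\to\tau(a)1$ weakly in the Banach space $A$, and Mazur's theorem gives the last assertion.\epf

\hd{Theorem 3.2.}
{\it For a countable virtually nilpotent group $G$, the map $k:E(G)\to\Prim(G)$ is bijective. If $\pi$ is irreducible and $\xi$ is a unit vector, the character with the same kernel as $\pi$ is}
$$f(g)=\lim_{n\to\infty}\langle\Av_n(\pi(g))\xi,\xi\rangle .$$

\pf Let $I\in\Prim(G)$. By Theorems 1.1 and 3.1, exactly one tracial state $f$ of $C^*(G)$ vanishes on $I$. It is extremal, because the tracial states vanishing on $I$ form a face. Since $I$ is maximal, $k(f)=I$. Conversely, any character with kernel $I$ vanishes on $I$ and so equals $f$. The formula was obtained in the proof of Theorem 3.1.\epf

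\hd{3.2. Hypercentral groups.}
Primitive quotients are simple for hypercentral groups too \cite{Ec}. A familiar product-type automorphism shows that Theorem 3.2 does not extend to them.

\hd{Example 3.3.}
For $n\ge2$, let $F_n\subset U(\ell^2((\Z/2)^n))$ be generated by the translations and the diagonal sign matrices. It is a finite $2$-group which spans the matrix algebra $M_{2^n}$. Put
$$x_n=\mathrm{diag}(-1,1,\dots,1),\qquad \theta=\textstyle\bigotimes_n\mathrm{Ad}\,x_n\quad\text{on}\quad B=\bigotimes_nM_{2^n}.$$
The group $G=(\bigoplus_nF_n)\rtimes_\theta\Z/2$ is hypercentral and generates $A=B\rtimes_\theta\Z/2$. Since $\|\mathrm{Ad}\,x_n-\mathrm{id}\|=2$ for all $n$, the automorphism $\theta$ is outer and $A$ is simple.

On the other hand $\sum\|x_n-1\|_2<\infty$. So in the tracial representation of $B$, the automorphism $\theta$ is implemented by the symmetry $v=\bigotimes x_n$, of trace $\prod_{n\ge2}(1-2^{1-n})\ne0$. Sending the generator of $\Z/2$ to $v$ and to $-v$ gives two different characters of $G$ with the same kernel.

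\part{\Large Structure of the primitive quotients}

\section{\large Preliminaries to Part II}

\hd{4.1. Notation.}
In \S\S 5--7, $A$ is an infinite-dimensional simple C*-algebra generated by a nilpotent group $G$. Let $\tau$ be its tracial state, which is faithful. Let $\M$ be the weak closure of $A$ on $L^2(A,\tau)$. It is an injective II$_1$ factor, hence hyperfinite \cite{Co}. Theorem 3.1 gives:

\smallskip
{\bf(U)} {\it On a $G$-invariant unital C*-subalgebra of $A$, the only invariant state is $\tau$, and there is no nonzero proper invariant closed ideal.}

\hd{4.2. Cuntz comparison.}
For positive elements, $a\precsim b$ means that $x_n^*bx_n\to a$ for some sequence $(x_n)$, and $a\sim b$ means $a\precsim b\precsim a$. We use the following standard rules \cite[\S1]{Ph}, where $t\ge0$:
\begin{equation}\label{cuntz}
\begin{array}{l}
\|a-b\|<\varepsilon\ \Rightarrow\ (a-\varepsilon-t)_+\precsim(b-t)_+,\\
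a\le b\ \Rightarrow\ (a-\varepsilon)_+\precsim(b-\varepsilon)_+,\\
(x^*x-\varepsilon)_+\sim(xx^*-\varepsilon)_+,\\
(a+b-2\varepsilon)_+\precsim(a-\varepsilon)_+\oplus(b-\varepsilon)_+ .
\end{array}
\end{equation}

\hd{4.3. Quoted results.}
A {\it Cartan subalgebra} of a unital C*-algebra is a maximal abelian subalgebra which is the range of a faithful conditional expectation and whose normalizers generate the algebra. An {\it order zero map} is a completely positive contraction which preserves orthogonality of positive elements.

\smallskip
{\bf(Q1)} \cite{BL} A separable nuclear C*-algebra with a Cartan subalgebra satisfies the UCT.

{\bf(Q2)} \cite{CFW} Any two Cartan subalgebras, in the von Neumann sense, of the hyperfinite II$_1$ factor are conjugate by an automorphism.

{\bf(Q3)} \cite{Lo,KW} Order zero maps from $M_n$ lift through quotients. For $\varepsilon>0$ there is $\delta>0$ with the following property: if a completely positive contraction $\psi$ from $M_n$ satisfies $\|\psi(X)\psi(X')\|\le\delta$ for all orthogonal positive contractions $X,X'$, then $\psi$ is within $\varepsilon$ of an order zero map.

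{\bf(Q4)} \cite{HO,CLS} A simple separable unital nuclear algebra $A\ne\C$ is $\JS$-stable if the following holds. For all $n$, all $\varepsilon>0$, all finite $F\subset A$ and all nonzero $a\in A_+$, there is an order zero map $\varphi:M_n\to A$ with
$$(1-\varphi(1)-\varepsilon)_+\precsim a,\qquad \|[\varphi(X),b]\|<\varepsilon\quad(\|X\|\le1,\ b\in F).$$

{\bf(Q5)} Simple separable unital nuclear $\JS$-stable algebras have nuclear dimension at most $1$ \cite{CETWW}. Those satisfying the UCT are classified by K-theory and traces; see \cite{CGSTW} for this theorem and its history.

{\bf(Q6)} \cite[Theorem C and the remark following it]{Sz} Every cocycle action of a countable amenable group on a simple separable unital nuclear $\JS$-stable algebra with a unique tracial state is equivariantly $\JS$-stable. In particular the twisted crossed product is $\JS$-stable.

\section{\large Construction of a Cartan subalgebra}

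\hd{5.1. Support of the character.}
For a subgroup $N\subset G$, write $B_N$ for the C*-subalgebra of $A$ generated by $N$. When $N$ consists of scalars, the next lemma is the kind of restriction on the support of a spin character that is used in \cite[\S12.1]{HH}.

\hd{Lemma 5.1.}
{\it Let $N$ be normal in $G$, and let $x\in G$ be central modulo $N$. Then either $x\in B_N$ or $\tau(xB_N)=0$.}

\pf The closed subspace $xB_N$ is invariant under conjugation by $G$. If $\tau(xb)\ne0$ for some $b\in B_N$, Theorem 3.1 gives $1\in xB_N$. Hence $x^{-1}\in B_N$, and so $x\in B_N$.\epf

\hd{5.2. Induction along a central series.}
Refine the upper central series to a chain of normal subgroups $(N_\alpha)_{\alpha\le\kappa}$, where $\kappa$ is a countable ordinal. We require that $N_0=\{1\}$, that $N_\kappa=G$, that unions are taken at limit ordinals, and that $N_{\alpha+1}=\langle N_\alpha,x_\alpha\rangle$ with $x_\alpha$ central modulo $N_\alpha$. Put $B_\alpha=B_{N_\alpha}$.

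Fix $\alpha$ and write $x=x_\alpha$. Let $l\Z=\{j\,;\,x^j\in B_\alpha\}$ with $l\ge0$. By Lemma 5.1 the spaces $x^jB_\alpha$ $(j\in\Z/l\Z)$ are mutually orthogonal in $L^2(A,\tau)$. Their sum is a dense $*$-subalgebra of $B_{\alpha+1}$. This has two consequences.

\smallskip
(a) The dual group $U_\alpha$ of $\Z/l\Z$ acts continuously on $B_{\alpha+1}$, with spectral subspaces $x^jB_\alpha$. Indeed, multiplication by $\zeta^j$ on $x^jB_\alpha$ is unitary on $L^2(B_{\alpha+1},\tau)$ and multiplicative on the dense subalgebra. This action commutes with $G$.

(b) The $\tau$-preserving expectation $E_\alpha:\M\to B_\alpha''$ maps $B_{\alpha+1}$ into $B_\alpha$. Since $E_\alpha E_\beta=E_\alpha$ for $\beta\ge\alpha$, induction on $\beta$ gives $E_\alpha(A)\subset B_\alpha$.

\hd{Proposition 5.2.}
{\it There are increasing $G$-invariant commutative subalgebras $D_\alpha\subset B_\alpha$ with the following properties.

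{\rm(i)} $D_\alpha$ is maximal abelian in $B_\alpha$.

{\rm(ii)} The $\tau$-preserving expectation $P_\alpha:\M\to D_\alpha''$ maps $B_\alpha$ into $D_\alpha$, and agrees with $P_\gamma$ on $B_\gamma$ for $\gamma<\alpha$.

{\rm(iii)} $D_{\alpha+1}$ is $U_\alpha$-invariant, with fixed point algebra $D_\alpha$. At a limit ordinal $\lambda$, the algebra $D_\lambda$ is the closure of $\bigcup_{\alpha<\lambda}D_\alpha$.}

\pf Put $D_0=\C$. Given $D_\alpha$, define $D_{\alpha+1}:=D_\alpha'\cap B_{\alpha+1}$. It is invariant under $G$ and under $U_\alpha$. So it is the closed span of the spaces of intertwining operators
$$L_j:=D_\alpha'\cap x^jB_\alpha\qquad(j\in\Z).$$
We have $L_0=D_\alpha$, $L_j^*=L_{-j}$ and $L_iL_j\subset L_{i+j}$, and each $L_j$ is $G$-invariant.

\stp1 If $L_j\ne0$, the closed span of $L_jL_j^*$ is a nonzero invariant ideal of $D_\alpha$, hence all of $D_\alpha$ by (U). So there are finitely many $w_i\in L_j$ with
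\begin{equation}\label{full}
\textstyle\sum_iw_iw_i^*=1 .
\end{equation}
It follows that $\{j\,;\,L_j\ne0\}$ is a subgroup $s\Z$, and that $L_{j+s}$ is spanned by $L_sL_j$ for all $j$. Thus $D_{\alpha+1}$ is generated by $D_\alpha$ and $L_s$.

\stp2 Let $w\in L_s$. The elements $a=w^*w$ and $b=ww^*$ lie in $D_\alpha$, so they commute with $w$. Then $a^2=w^*bw=ab$ and $b^2=waw^*=ab$, whence $a=b$. By polarization, $w^*w'=w'w^*$ for all $w,w'\in L_s$. By Fuglede's theorem, $ww'=w'w$ as well. Hence $D_{\alpha+1}$ is commutative. Being the relative commutant of its subalgebra $D_\alpha$, it is maximal abelian in $B_{\alpha+1}$.

\stp3 By orthogonality of the spectral subspaces, $P_{\alpha+1}=P_\alpha$ on $B_\alpha$, and $P_{\alpha+1}$ vanishes on $x^jB_\alpha$ if $L_j=0$. If $L_j\ne0$ and $b\in x^jB_\alpha$, then $w_i^*b\in B_\alpha$, and (\ref{full}) gives
$$P_{\alpha+1}(b)=\textstyle\sum_iw_iP_\alpha(w_i^*b)\in D_{\alpha+1}.$$

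\stp4 At a limit $\lambda$, define $D_\lambda$ as in (iii). Since $P_\alpha\to P_\lambda$ pointwise in $L^2$, we have $P_\lambda=P_\gamma$ on $B_\gamma$, and (ii) follows. Suppose $a\in B_\lambda$ commutes with $D_\lambda$. By (b), $E_\alpha(a)\in D_\alpha'\cap B_\alpha=D_\alpha$ for $\alpha<\lambda$. As $E_\alpha(a)\to a$ in norm, $a\in D_\lambda$.\epf

Put $D=D_\kappa$ and $P=P_\kappa$. The expectation $P$ preserves $\tau$, so it is faithful and $G$-equivariant. With (Q1) we obtain:

\hd{Theorem 5.3.}
{\it $D$ is a Cartan subalgebra of $A$ normalized by $G$. In particular $A$ satisfies the UCT.}

\section{\large Comparison on the spectrum}

\hd{6.1. The tower of spectra.}
Write $D_\alpha=C(Y_\alpha)$. By (U), the action of $G$ on $Y_\alpha$ is minimal and has a unique invariant probability measure. We denote all these measures by $\nu$. They are ergodic and have full support. If $Y_\alpha$ is infinite, it has no isolated points and $\nu$ has no atoms.

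By Proposition 5.2\,(iii), $Y_\alpha=Y_{\alpha+1}/U_\alpha$, and $Y_\lambda=\varprojlim Y_\alpha$ at limit ordinals. The fixed point set in $Y_{\alpha+1}$ of an element of $U_\alpha$ is closed and $G$-invariant, so it is empty or the whole space. After dividing by the kernel, we thus have a free action of the circle or of a finite cyclic group.

\hd{Notation 6.1.}
For $K$ closed and $O$ open in a compact metrizable $G$-space, write $K\prec O$ if $K$ is covered by finitely many compact sets $K_i$ having pairwise disjoint translates $g_iK_i\subset O$. A uniquely ergodic $G$-space has {\it comparison} if $\nu(K)<\nu(O)$ implies $K\prec O$ (cf.\ \cite{Ke}).

\smallskip
The following rules are immediate. If $K\prec O$, the same holds for some closed neighbourhood of $K$. If $K_1\prec O_1$ and $K_2\prec O_2$ with $O_1\cap O_2=\emptyset$, then $K_1\cup K_2\prec O_1\cup O_2$. If $K\prec V$ and $\overline V\prec O$, then $K\prec O$. The relation is preserved by taking preimages under factor maps.

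\hd{6.2. One step of the tower.}

\hd{Lemma 6.2.}
{\it Let $Z$ be a minimal, uniquely ergodic, compact metrizable $G$-space. Let a closed subgroup $U$ of $\mathbb R/\Z$ act freely and continuously on $Z$, commuting with $G$. If $Y=Z/U$ has comparison, so does $Z$.}

\pf We may assume that $Z$ is infinite, since a finite transitive $G$-set has comparison. Let $p:Z\to Y$ be the quotient map and $m$ the Haar probability measure of $U$. Put $I_r=\{u\in U\,;\,|u|\le r\}$. By uniqueness, $\nu$ is $U$-invariant. A Borel section of $p$ therefore identifies $(Z,\nu)$ with $(Y\times U,\nu\times m)$.

\stp1 {\it For every nonempty open $O_2\subset Z$ there is $\eta>0$ such that $p^{-1}(C)\prec O_2$ for all closed $C\subset Y$ with $\nu(C)<\eta$.}

If $Y$ is finite, take $\eta=1/|Y|$. Otherwise choose $s>0$ and a nonempty open set $O_3$ with $I_sO_3\subset O_2$. Cover one fibre $p^{-1}(y)$ by sets $I_sz_1,\dots,I_sz_n$. Choose disjoint nonempty open sets $W_1,\dots,W_n\subset p(O_3)$. By minimality there are $g_j\in G$ with $g_jz_j\in O_3\cap p^{-1}(W_j)$. The sets $g_jI_sz_j$ are then disjoint subsets of $O_2$. So $p^{-1}(y)\prec O_2$, and hence $p^{-1}(\overline V)\prec O_2$ for some open neighbourhood $V$ of $y$. By comparison in $Y$, the number $\eta=\nu(V)$ works.

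\stp2 {\it Let $O_1\subset Z$ be open and nonempty, and let $K$ be closed with $\nu(K)<\delta:=\nu(O_1)/6$. For every $\eta>0$ there is a compact $C\subset Y$ with $\nu(Y\setminus C)<\eta$ and $K\cap p^{-1}(C)\prec O_1$.}

If $U$ is the circle, take $r=1/(2q)$ with $q$ a large integer, and $\Lambda=q^{-1}\Z/\Z$. If $U$ is finite, take $r<1/(3|U|)$ and $\Lambda=U$. In both cases the sets $u+I_r$ $(u\in\Lambda)$ cover $U$ with null overlaps, and $m(I_{3r})\le3m(I_r)$. Put $O^{(j)}=\{z\,;\,I_{jr}z\subset O_1\}$. We take $r$ so small that
$$\nu(I_{2r}K)<\delta,\qquad \nu(O^{(2)})>3\delta .$$

For a Borel set $S\subset Z$ meeting each fibre in a countable set, put $\mu(S)=\int\#(S\cap p^{-1}(y))\,d\nu(y)$. This quantity is $G$-invariant. Let $X=(Y\times\Lambda)\cap I_rK$. Then $K\subset I_rX\subset I_{2r}K$, so
$$m(I_r)\mu(X)=\nu(I_rX)<\delta .$$

Enumerate $G=\{g_1,g_2,\dots\}$. Put $T_0=\emptyset$, and define Borel sets inductively by
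$$X_i=\Big\{x\in X\setminus\bigcup_{j<i}X_j\ ;\ g_ix\in O^{(1)}\setminus I_{2r}T_{i-1}\Big\},\qquad T_i=T_{i-1}\cup g_iX_i .$$
By construction, the sets $g_iI_rX_i$ are pairwise disjoint subsets of $O_1$. Put $T=\bigcup T_i$ and $X_\infty=X\setminus\bigcup X_i$.

No $G$-translate of a point of $X_\infty$ lies in $O^{(1)}\setminus I_{2r}T$. Hence the invariant set $G\cdot I_rX_\infty$ is disjoint from $O^{(2)}\setminus I_{3r}T$. The latter set has positive measure, because
$$\nu(I_{3r}T)\le3m(I_r)\mu(T)\le3m(I_r)\mu(X)<3\delta .$$
By ergodicity $I_rX_\infty$ is null, and so $p(X_\infty)$ is null.

Each fibre contains finitely many points of $X$. So $p(X\setminus\bigcup_{i\le n}X_i)$ has measure less than $\eta/2$ for some $n$. By Lusin's theorem choose a compact set $C$, disjoint from this set and with $\nu(Y\setminus C)<\eta$, on which the section and the indicator functions of the sets $\{y\,;\,(y,u)\in X_i\}$ $(i\le n,\ u\in\Lambda)$ are continuous. The sets $I_r(X_i\cap p^{-1}(C))$, $i\le n$, are then compact. They cover $K\cap p^{-1}(C)$, and their translates by the $g_i$ are disjoint in $O_1$.

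\stp3 {\it For every nonempty open $O\subset Z$ there is $\delta>0$ such that $K\prec O$ for all closed $K$ with $\nu(K)<\delta$.}

Take disjoint nonempty open sets $O_1,O_2\subset O$, with $\eta$ from Step 1 and $\delta,C$ from Step 2. Some closed neighbourhood $K'$ of $K\cap p^{-1}(C)$ satisfies $K'\prec O_1$. The compact set $K\setminus\mathrm{int}\,K'$ projects into $Y\setminus C$, so it is $\prec O_2$ by Step 1. Hence $K\prec O$.

\stp4 Now let $\nu(K)<\nu(O)$. Choose disjoint open sets $O_1,O_2\subset O$ with $\nu(O_1)>\nu(K)$ and $O_2\ne\emptyset$. Let $\delta$ be given by Step 3 for $O_2$. By ergodicity, $K$ can be partitioned, up to a null set, into countably many Borel sets having disjoint translates in $O_1$. By inner regularity there is a compact $K_1\subset K$ with $K_1\prec O_1$ and $\nu(K\setminus K_1)<\delta$. Take a closed neighbourhood $K'\prec O_1$ of $K_1$. Then $K\setminus\mathrm{int}\,K'\prec O_2$, and so $K\prec O$.\epf

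\hd{Theorem 6.3.}
{\it Every $Y_\alpha$ has comparison. In particular the spectrum $Y=Y_\kappa$ of $D$ has comparison.}

\pf The space $Y_0$ is a point, and Lemma 6.2 gives the successor step. Let $\lambda$ be a limit ordinal, with projections $p_\alpha:Y_\lambda\to Y_\alpha$, and let $\nu(K)<\nu(O)$ in $Y_\lambda$. Put
$$K_\alpha=p_\alpha(K),\qquad O_\alpha=Y_\alpha\setminus p_\alpha(Y_\lambda\setminus O).$$
Their preimages decrease to $K$ and increase to $O$ respectively. So $\nu(K_\alpha)<\nu(O_\alpha)$ for some $\alpha<\lambda$. Then $K_\alpha\prec O_\alpha$, and taking preimages gives $K\prec O$.\epf

\section{\large $\JS$-stability in the nilpotent case}

\hd{7.1. Monomial elements.}
Let $g\in G$. If $f\in D$ vanishes outside $\Fix(g)$, then $fg=gf$ commutes with $D$. Also $(d-g^{-1}dg)P(g)=0$ for all $d\in D$. Hence
\begin{equation}\label{fix}
fg\in D\ \text{ for such } f,\qquad P(g)=0\ \text{ outside }\Fix(g).
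\end{equation}
Call $y\in Y$ {\it regular} if every $g$ fixing $y$ fixes a neighbourhood of $y$. Regular points are dense by Baire's theorem.

Fix a regular point $y$, and let $\xi$ be the cyclic vector in the GNS representation of the state $a\mapsto P(a)(y)$. This representation is faithful, since $A$ is simple. Each $d\in D$ acts on $g\xi$ by the scalar $d(gy)$. If $gy=y$, then (\ref{fix}) gives $g\xi\in\C\xi$. So we obtain an orthonormal basis $(\xi_z)_{z\in Gy}$ in which $D$ is diagonal, $G$ permutes the lines $\C\xi_z$, and
$$\langle a\xi_z,\xi_z\rangle=P(a)(z)\qquad(a\in A).$$
In particular $Y$ is infinite, since $A$ is infinite-dimensional.

Call $v\in A$ {\it monomial} if its matrix has at most one nonzero entry in each row and in each column. Products and adjoints of monomial elements are monomial.

\hd{Lemma 7.1.}
{\it If $x$ is a sum of $r$ monomial elements, then $x^*x\le rP(x^*x)$.}

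\pf Each row of $x$ has at most $r$ nonzero entries. For $\eta=\sum\eta_z\xi_z$, the Cauchy--Schwarz inequality gives
$$\|x\eta\|^2\le r\textstyle\sum_z|\eta_z|^2\|x\xi_z\|^2=r\langle P(x^*x)\eta,\eta\rangle .$$
\epf

\hd{7.2. Small elements.}
Let $J\subset\ell^\infty(A)$ consist of the sequences $(x_k)$ such that, for every $\varepsilon>0$ and every nonzero $a\in A_+$, we have $(x_k^*x_k-\varepsilon)_+\precsim a$ for all large $k$. This is the ideal of Cuntz-null sequences considered in \cite{FLL}.

\hd{Lemma 7.2.}
{\it {\rm(i)} For every nonzero $a\in A_+$ there is a nonzero $b\in D_+$ with $b\precsim a$.

{\rm(ii)} $J$ is a closed two-sided ideal of $\ell^\infty(A)$.

{\rm(iii)} Let $(x_k)$ be bounded, with $\|x_k\|_2\to0$. If each $x_k$ is a sum of $r$ monomial elements, with $r$ fixed, then $(x_k)\in J$.}

\pf (i) We may assume $\|P(a)\|=1$. Take $a_0$ in the span of $G$ with $\|a-a_0\|<1/4$, and a regular point $y$ with $P(a)(y)>3/4$. Let $f\in D_+$ be a contraction with $f(y)=1$ and with small support. By (\ref{fix}), $fgf=fP(g)f$ for each of the finitely many $g$ occurring in $a_0$; both sides vanish when $gy\ne y$. Hence $\|faf-fP(a)f\|<1/2$. So $b=(fP(a)f-1/2)_+$ is nonzero, and $b\precsim faf\precsim a$.

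(ii) The first three rules in (\ref{cuntz}) show that $J$ is closed, self-adjoint and stable under left multiplication. Since $Y$ has no isolated points, (i) shows that every nonzero $a\in A_+$ dominates $b_1\oplus b_2$ for some nonzero $b_1,b_2$. The last rule in (\ref{cuntz}) and the inequality $(x+y)^*(x+y)\le2x^*x+2y^*y$ now show that $J$ is closed under sums.

(iii) Given $a$, take $b$ as in (i) and put $O=\{b>0\}$. By Lemma 7.1,
$$(x_k^*x_k-\varepsilon)_+\precsim f_k:=(rP(x_k^*x_k)-\varepsilon)_+ .$$
The support $K_k$ of $f_k$ has measure at most $r\|x_k\|_2^2/\varepsilon$. By Theorem 6.3, $K_k\prec O$ for large $k$. A partition of unity then gives $f_k=\sum_ih_i$ with $h_i\in D_+$, where suitable translates $g_ih_ig_i^{-1}$ have disjoint supports in $O$. Hence
$$f_k\precsim\textstyle\bigoplus_ih_i\sim\sum_ig_ih_ig_i^{-1}\precsim b\precsim a.$$
\epf

\hd{7.3. Almost central matrix units.}

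\hd{Lemma 7.3.}
{\it For each $n$ there is a unital $*$-homomorphism $M_n\to\ell^\infty(A)/J$ whose range commutes with the image of $A$.}

\pf \stp1 {\it $D''=L^\infty(Y,\nu)$ is a Cartan subalgebra of $\M$.}
Let $E$ be the $\tau$-preserving expectation onto $D'\cap\M$, and let $g\in G$. We have $(d-g^{-1}dg)E(g)=0$ for $d\in D$, so $E(g)=1_{\Fix(g)}E(g)$. By Proposition 2.2 we may replace $\Fix(g)$ here by its interior $O$. Then $E(g)=E(1_Og)$, and $1_Og\in D''$ by (\ref{fix}). So $D''$ is maximal abelian. It is normalized by $G$, which generates $\M$.

\stp2 {\it Every partial isometry $e\in\M$ normalizing $D''$ is an $L^2$-limit of monomial contractions in $A$.}
For $g\in G$, the partial isometry $eg^{-1}$ normalizes the maximal abelian algebra $D''$. So $P(eg^{-1})=q_geg^{-1}$ for a projection $q_g\le ee^*$ in $D''$. If $q=ee^*-\bigvee_gq_g$, then $qe$ is orthogonal to every $g\in G$, so $q=0$. Making the $q_g$ disjoint, we get
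$$e=\textstyle\sum_gf_g\,g,\qquad f_g\in D'',\quad |f_g|=1_{S_g}.$$
Here the sets $S_g$ are disjoint, and so are the sets $g^{-1}S_g$.

Keep finitely many terms. By Lusin's theorem, approximate each $f_g$ in $L^2$ by a continuous contraction supported in a small neighbourhood of a compact subset of $S_g$. We can keep these supports disjoint, and also their translates by $g^{-1}$. The resulting sum is a monomial contraction close to $e$.

\stp3 By (Q2), the pair $(\M,D'')$ is isomorphic to the infinite tensor power of $M_n$ with its diagonal subalgebra. The matrix units $e_{ij}^{(k)}$ of the $k$-th factor normalize $D''$, and $\|[e_{ij}^{(k)},g]\|_2\to0$ for $g\in G$. Choose monomial contractions $v_{ij}^{(k)}\in A$ with $\|v_{ij}^{(k)}-e_{ij}^{(k)}\|_2\to0$, and put $v_{ij}=(v_{ij}^{(k)})_k$. Each of the sequences
$$v_{ij}v_{i'j'}-\delta_{ji'}v_{ij'},\qquad v_{ij}^*-v_{ji},\qquad 1-\textstyle\sum_iv_{ii},\qquad gv_{ij}-v_{ij}g$$
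is $L^2$-null, and its terms are sums of at most $n+1$ monomial elements. By Lemma 7.2\,(iii) they all lie in $J$.\epf

\hd{Theorem 7.4.}
{\it An infinite-dimensional simple C*-algebra generated by a countable nilpotent group is $\JS$-stable.}

\pf Let $n,\varepsilon,F,a$ be as in (Q4), where we may assume that $F$ consists of contractions. By (Q3), lift the homomorphism of Lemma 7.3 to an order zero map $\psi:M_n\to\ell^\infty(A)$. Then $1-\psi(1)\in J$ and $[\psi(X),b]\in J$ for $b\in A$.

Let $u$ run through an approximate unit of $J$ which is quasicentral for $\ell^\infty(A)$, and put $\psi_u=(1-u)\psi(\cdot)(1-u)$. Then $\|[\psi_u(X),b]\|\to0$, and $\|\psi_u(X)\psi_u(X')\|\to0$ for orthogonal positive $X,X'$. Both limits are uniform on the unit ball of $M_n$. By (Q3) we can therefore find $u$ and an order zero map $\varphi=(\varphi_k):M_n\to\ell^\infty(A)$ with
$$\|\varphi-\psi_u\|<\varepsilon/4,\qquad \|[\psi_u(X),b]\|<\varepsilon/2\quad(\|X\|\le1,\ b\in F).$$
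Each $\varphi_k$ satisfies the commutator condition in (Q4). The element $(c_k):=1-\psi_u(1)$ is positive and lies in $J$. So for large $k$,
$$(1-\varphi_k(1)-\varepsilon)_+\precsim(c_k-\varepsilon/2)_+\precsim a .$$
Now (Q4) applies.\epf

\section{\large Heredity from a subgroup of finite index, and the spin case}

\hd{8.1. Virtually nilpotent groups.}

\hd{Theorem 8.1.}
{\it An infinite-dimensional simple C*-algebra $A$ generated by a countable virtually nilpotent group $G$ is $\JS$-stable.}

\pf Let $N$ be a nilpotent normal subgroup of finite index. By Theorem 3.1, $B_N$ has no nonzero proper $G$-invariant closed ideal. A maximal ideal of $B_N$ has finitely many $G$-translates, and their intersection is therefore zero. So $B_N$ is a finite direct sum of simple algebras, permuted transitively by $G$. They are infinite-dimensional, because $A$ is.

Let $p$ be the unit of one summand, and let $G_1$ be the stabilizer of $p$. By Theorems 3.1 and 7.4, $pB_N$ has a unique tracial state and is $\JS$-stable. Since $pgp=0$ for $g\notin G_1$, the corner $pAp$ is generated by $pB_N$ and $pG_1$. It is thus a quotient of a twisted crossed product of $pB_N$ by $G_1/N$, which is $\JS$-stable by (Q6). Finally, $\JS$-stability passes to quotients and is invariant under stable isomorphism \cite{TW}.\epf

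\hd{8.2. Linear and spin representations.}
Combining Theorems 1.1, 3.1, 5.3 and 8.1 with \S 1.2 and (Q5), we reach the final result.

\hd{Theorem 8.2.}
{\it Let $\pi$ be an irreducible unitary representation, linear or projective, of a countable virtually nilpotent group $G$. Put $A=C^*(\pi(G))$.

{\rm(i)} $A$ is simple and has exactly one tracial state $\tau$.

{\rm(ii)} Either $A$ is a matrix algebra, or it is $\JS$-stable. In both cases it has nuclear dimension at most $1$.

{\rm(iii)} If $G$ is nilpotent, $A$ satisfies the UCT. The infinite-dimensional algebras which arise in this case are classified by
$$\big(K_0(A),\ [1],\ K_1(A),\ \tau_*:K_0(A)\to\mathbb R\big).$$}

A $2$-cocycle $\sigma$ on $G$ satisfies {\it Kleppner's condition} if no nontrivial element $g$ with finite conjugacy class has $\sigma(g,h)=\sigma(h,g)$ for all $h$ commuting with $g$. For virtually nilpotent $G$ this is equivalent to simplicity of $C^*(G,\sigma)$ \cite{BO}.

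\hd{Corollary 8.3.}
{\it If $G$ is countably infinite and virtually nilpotent, and $\sigma$ satisfies Kleppner's condition, then $C^*(G,\sigma)$ is $\JS$-stable.}

\section{\large Summary and preceding works}

\hd{9.1. Summary.}
In the table, the last two columns refer to all infinite-dimensional primitive quotients of $C^*(G)$.

\begin{center}\small
\begin{tabular}{|l|c|c|c|}
\hline
class of countable groups & $k$ bijective & $\JS$-stable & UCT\\
\hline\hline
finitely generated nilpotent & \cite{Ho,Ka} & \cite{EM} & \cite{EG}\\
\hline
nilpotent & Th.\,3.2 & Th.\,7.4 & Th.\,5.3\\
\hline
virtually nilpotent & Th.\,3.2 & Th.\,8.1 & not treated\\
\hline
hypercentral & fails, Ex.\,3.3 & not treated & not treated\\
\hline
\end{tabular}

\smallskip
{\bf Table 9.1.} Characters and primitive quotients.
\end{center}

\hd{9.2. Works of Howe, Kaniuth and Carey--Moran.}
For finitely generated nilpotent groups, a faithful character vanishes outside the subgroup of elements with finite conjugacy class. This determines the character from its kernel. Carey and Moran \cite{CM} extended the correspondence to a larger class, and gave a nilpotent group for which this vanishing fails; see also \cite{BKM}. Lemma 5.1 is the form of the vanishing which survives in general. In our order of proof it is a consequence of the uniqueness of the trace.

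\hd{9.3. Works of Eckhardt and coauthors.}
Finite nuclear dimension was proved for finitely generated nilpotent groups in \cite{EM}, for finitely generated virtually nilpotent groups in \cite{EGM}, and for virtually polycyclic groups, with twists, in \cite{EW}. The bounds depend on the Hirsch length, and so do not pass to infinite unions. Our proof does not use these results. Its outline, which is dynamical comparison followed by tracial $\JS$-absorption, is that of Kerr \cite{Ke} for free actions. Our action on $Y$ need not be free, and $Y$ need not be finite-dimensional. Proposition 2.2 and Lemma 6.2 deal with these two points.

\hd{9.4. Work of Omland.}
Omland \cite{Om} studies selflessness of twisted group C*-algebras of amenable groups, and identifies $\JS$-stability as the missing step outside the finitely generated setting. Corollary 8.3 supplies this step for all virtually nilpotent groups. We do not settle it for the larger class of FC-hypercentral groups.

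\end{document}
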